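\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algcompatible,float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\bn}[1]{\lVert #1\rVert_{\square}}
\newcommand{\vin}{\mathsf{in}}
\newcommand{\vout}{\mathsf{out}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Quantum-inspired inversion of full-rank matrices,\\
and the sparsity patterns that allow an exponential speed-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
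We determine for which fixed sparsity patterns quantum matrix inversion gives an
exponential speed-up in query complexity: exactly those that contain an
exponentially large clique as a shallow minor. On all other patterns it can be
``dequantised'', although the matrices have full rank. For sparse planar and
minor-free patterns, and for well-shaped meshes in any fixed dimension, we sample
from the solution of an $n$-dimensional system with condition number $\kappa$
using $(\kappa\log n)^{O(\log\kappa)}$ classical queries. The exponent
$\log\kappa$ is optimal, already for planar graphs. The upper bounds come from a
length-square sampling algorithm that simulates the quantum singular value
transformation in quasi-polynomial time, assuming low rank only for the
\emph{off-diagonal blocks} of the matrix. It also applies to dense kernel
matrices with polynomial decay.
\end{abstract}

\section{Introduction}

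A quantum computer can sample from the solution of a well-conditioned sparse
linear system in time polylogarithmic in the dimension~\cite{HHL}. Building on
work of Tang~\cite{Tang}, Gily\'en, Lloyd and Tang~\cite{GLT} and Chia, Lin and
Wang~\cite{CLW} showed that length-square sampling does the same classically for
low-rank systems. The method now covers low-rank singular value transformation in
general~\cite{GSLW,CGLLTW,BT}, and its quartic dependence on the Frobenius norm
is tight~\cite{CHKO}. It gives no polylogarithmic bound for well-conditioned
invertible matrices. The authors of~\cite{GLT} suggested that exponential
speed-ups come from high rank, and left open which problems actually have one. In
this work we settle the question for matrix inversion with any given sparsity
pattern. High rank is not enough: the rank has to be high \emph{across cuts} of
the index set, however the indices are ordered.

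Suppose we want to solve $Ax=b$, where $A\in\C^{n\times n}$, $\nrm A\le1$ and
$\nrm{A^{-1}}\le\kappa$ with $\kappa\ge2$. Let $\Gamma$ be a graph on $[n]$ of
degree at most $s$. We say that $A$ has \emph{pattern} $\Gamma$ if $A_{ij}=0$ for
all distinct non-adjacent $i,j$. The pattern is known, and the entries have to be
queried. Let $R(\Gamma,\kappa)$ be the worst-case number of accesses (entries of
$A$ and $b$, length-square samples of $b$) that a classical algorithm needs to
sample from $|x_i|^2/\nrm x^2$ within total variation distance $1/50$. With the
quantum versions of these oracles, $\poly(s,\kappa)$ accesses
suffice~\cite{HHL,CKS}. Let $\omega_r(\Gamma)$ be the size of the largest
\emph{depth-$r$ clique minor}, that is, the largest number of disjoint trees of
radius at most $r$ in $\Gamma$ of which every two are joined by an edge. We prove
\begin{equation}\label{eq:main}
\omega_{r}(\Gamma)^{1/3}\;\le\;R(\Gamma,\kappa)\;\le\;
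\big(s\,\kappa\,\omega_{r'}(\Gamma)\log n\big)^{O(\log\kappa)},
\end{equation}
where $r=\Omega((\kappa/\log^2n)^{1/4})$ and $r'=\kappa^{O(1)}\log^2n$. The lower
bound needs $r\ge1$ and $\omega_r$ larger than an absolute constant. So when $s$
and $\kappa$ are polylogarithmic, shallow clique minors determine $\log R$ up to
a polynomial change of depth and factors of $\log\log n$.

For general sparse matrices, classical algorithms apply a polynomial of degree
$d$ at cost $s^{O(d)}$~\cite{GLG}, and exponential cost is unavoidable in the
worst case~\cite{MS,GL}. The closest earlier result is that of Sakamoto and
Fujii~\cite{SF}, who dequantise patterns whose balls grow polynomially by reading
the whole light cone. As they point out, this excludes even the binary tree.
Indeed, trees are known to support a superpolynomial quantum
speed-up~\cite{ZKH}. Classical solvers such as nested dissection~\cite{LRT} and
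hierarchical matrix arithmetic~\cite{Hack} exploit the same structure as we do,
but take at least linear time. Our algorithm can be seen as a sublinear version
of the latter. On the graph side we use the separator argument of Plotkin, Rao
and Smith~\cite{PRS}, in a weighted form similar to that of
Dvo\v r\'ak~\cite{Dv}.

As an application, take a linear system on an adaptively refined mesh. Balls in
such a mesh can grow exponentially. However, $\omega_r=r^{O(1)}$ for simplicial
meshes of bounded aspect ratio in fixed dimension~\cite{PRS}. The same holds for
every subgraph-closed class whose $k$-vertex graphs have balanced separators of
size $O(k^{1-\Omega(1)})$~\cite{DN}. On all such patterns, if $s$ and $\kappa$
are polylogarithmic, then $2^{O((\log\log n)^2)}$ classical queries suffice. A
second application is to dense kernel matrices with polynomial decay, for which
Nguyen, Kiani and Lloyd~\cite{NKL} gave a quantum solver with running time
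$\kappa\polylog n$. For polylogarithmic $\kappa$ we sample from the solution in
classical \emph{time} $2^{O((\log\log n)^2)}$, with no preprocessing of the
matrix.

\section{The algorithm}

We write $\nrm\cdot$ for the Euclidean and operator norms, $\nrm\cdot_F$ for the
Frobenius norm, $\id$ for the identity, and $T_m,U_m$ for the Chebyshev
polynomials. Arithmetic operations have unit cost, and $n\ge2$. The length-square
distribution of a vector $v$ is $q^{(v)}_i=|v_i|^2/\nrm v^2$. \emph{Length-square
access} to a unit vector means that we can query its entries and sample from this
distribution. We use the bound~\cite{Tang}
\begin{equation}\label{eq:tv}
\nrm{q^{(v)}-q^{(w)}}_{TV}\le 2\nrm{v-w}/\nrm w.
\end{equation}

We solve a more general problem than inversion. For $\nrm A\le1$ let
$H=A\otimes|0\rangle\langle1|+A^\dagger\otimes|1\rangle\langle0|$.

\begin{definition}[Singular value transformation]\label{def:svt}
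We are given $\eps\in(0,\frac12]$, length-square access to a unit vector
$b\in\C^{2n}$, and $p=\sum_{m=0}^da_mT_m$ with $d\ge2$ and $|p|\le1$ on $[-1,1]$.
We are promised that $y=p(H)b$ has norm at least $\eps$. With probability at
least $1-\eps$ we must provide queries to a vector $\tilde y$ with
$\nrm{\tilde y-y}\le\eps\nrm y$, and samples from a distribution $\eps$-close to
$q^{(y)}$ in total variation. The \emph{cost} is the time per query or sample.
\end{definition}

Note that $|a_m|\le2$. For inversion take $t=\lceil\kappa^2\ln(1/\eps)\rceil$
and, as in~\cite{CKS}, $p(z)=(1-(1-z^2)^t)/(z\sqrt t)$. Then $|p|\le1$, because
the numerator is at most $\min(1,tz^2)$. If $\nrm{A^+}\le\kappa$, then
$\sqrt t\,p(H)(b\otimes|0\rangle)$ equals $A^+b\otimes|1\rangle$ up to relative
error $\eps$. Assume, as in~\cite{GLT}, that the projection of $b$ to the column
space has norm $\Omega(1)$. Then regression is an instance of
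Definition~\ref{def:svt} with $d=O(\kappa^2\log(1/\eps))$ and precision
$\Theta(\eps/\sqrt d)$.

Next we describe the access to matrices. By padding with zeros, let the index set
be $[2^L]$. For $1\le k\le L$, the \emph{level-$k$ intervals} are the $2^k$
dyadic intervals of length $2^{L-k}$, and $I'$ denotes the sibling of $I$. Level
$L+1$ consists of the singletons again, now with $I'=I$. The sets $I\times I'$
are the \emph{blocks}. They partition the matrix, with level $L+1$ forming the
diagonal. A \emph{box} is a product of two dyadic intervals that lies within one
block. Let $\bn M$ be the largest Frobenius norm of a block of $M$.

\begin{definition}[Hierarchical access]\label{def:access}
Let $\Phi\ge1$ and $\gamma\ge0$. We have \emph{$(\Phi,\gamma)$-access} to $M$ if
we can query its entries, and there are weights $\mu_{ij}>0$, summing to one on
each block, such that
\begin{enumerate}
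\item $|M_{ij}|^2\le\Phi\mu_{ij}$ for all $i,j$;
\item for every box $Q$ we can query a fixed number within a factor
$e^{\pm\gamma}$ of $\mu(Q)=\sum_{(i,j)\in Q}\mu_{ij}$.
\end{enumerate}
\end{definition}

Suppose that $\bn A\le F$ and that we can query the sum of $|A_{ij}|^2$ over any
box. Then the weights
\begin{equation}\label{eq:ds}
\mu_{ij}=\frac{|A_{ij}|^2+|I|^{-2}}{\nrm{A_{I\times I'}}_F^2+1},
\qquad (i,j)\in I\times I',
\end{equation}
give $(F^2+1,0)$-access. Each entry lies in $O(\log^2n)$ boxes, so these sums can
be kept in a tree-like dynamic data structure, much like the one used
in~\cite{GLT}. If all blocks have rank at most $k$, then we can take $F^2=k$,
whatever the rank of $A$.

The idea of the algorithm is that hierarchical access is approximately closed
under matrix multiplication, with polynomial overhead. Repeated squaring then
reaches degree $d$ in $\log d$ rounds. There are two obstacles. First, the
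natural weights for a product square the parameter $\Phi$, which after $\log d$
rounds is exponential in $d$. We therefore use them only to estimate the true box
sums of the product, and this resets $\Phi$. Second, errors measured in $\bn\cdot$
may grow by a large factor in each round. We use a different norm, in which they
grow by a constant factor.

\begin{theorem}[Correctness]\label{thm:corr}
Given $(\Phi,0)$-access to $A$, Algorithm~\ref{alg} solves the singular value
transformation problem.
\end{theorem}

\begin{theorem}[Complexity]\label{thm:cplx}
The cost of Algorithm~\ref{alg} is $(\Phi\,d\log n/\eps)^{O(\log d)}$.
\end{theorem}

In the next two theorems the only access to $A$ is through its entries.

\begin{theorem}[Sparse matrices]\label{thm:sparse}
Let $A$ have a known pattern $\Gamma$ of degree at most $s$, where $s\ge2$. The
singular value transformation problem can be solved at cost
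\[
\big(s\,d\,\omega_r(\Gamma)\log n/\eps\big)^{O(\log d)},
\qquad r=O\big((d/\eps)^6\log^2n\big),
\]
using a table that is computed from $\Gamma,d,\eps$ in time $\poly(n,d,1/\eps)$.
The table does not depend on $A$ or $b$, so building it takes no queries.
\end{theorem}

\begin{theorem}[Decaying kernels]\label{thm:kernel}
Fix $D,c\ge1$. Let $A$ be indexed by a $D$-dimensional grid $[m]^D$, with
$|A_{ij}|\le c(1+\nrm{i-j}_\infty)^{-D}$, and let all rows and columns have
$\ell_1$-norm at most one.\footnote{This includes the kernels
$\nrm{i-j}^{-a}$ with bounded diagonal, for every fixed $a>0$, after division by
the largest absolute row sum.} The singular value transformation problem can be
solved at cost $(d\log n/\eps)^{O(\log d)}$, with no preprocessing.
\end{theorem}

\begin{theorem}[Lower bounds]\label{thm:lower}
There is a constant $C$ such that the following hold, even when $b$ is a known
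basis vector.
\begin{enumerate}
\item[(a)] If $r\ge1$, $\omega_r(\Gamma)\ge C$ and $\kappa\ge Cr^4\log^2n$, then
$R(\Gamma,\kappa)\ge\omega_r(\Gamma)^{1/3}$.
\item[(b)] For every $\kappa\ge C$ there is a planar graph $\Gamma$ of degree at
most $4$ on $\kappa^{O(\log\kappa)}$ vertices with
$R(\Gamma,\kappa)\ge\kappa^{\Omega(\log\kappa)}$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:sparse} and~\ref{thm:lower}(a) give~\eqref{eq:main}. We call a
speed-up exponential if the classical cost is exponential in some positive power
of $\log n$ while the quantum cost is $\polylog n$.

\begin{corollary}[Dichotomy]\label{cor}
Let $(\Gamma_n)$ be $n$-vertex patterns of degree $\polylog n$. The following are
equivalent.
\begin{enumerate}
\item For some $\kappa=\polylog n$ and $\delta>0$, we have
$R(\Gamma_n,\kappa)\ge2^{\log^\delta n}$ for all large $n$.
\item For some $r=\polylog n$ and $\delta>0$, we have
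$\omega_r(\Gamma_n)\ge2^{\log^\delta n}$ for all large $n$.
\end{enumerate}
Moreover, for planar patterns of degree at most $4$ and any size, with $b$ a
basis vector, the worst-case classical query complexity is
$\kappa^{\Theta(\log\kappa)}$.
\end{corollary}

\begin{proof}
The second statement implies the first by Theorem~\ref{thm:lower}(a). Conversely,
\eqref{eq:main} gives
$\log R\le O(\log\log n)(\log\omega_{r'}+\log\log n)$. For planar graphs
$\omega_r\le4$. If $b$ is a basis vector, then $p(H)b$ depends only on a ball of
radius $d=O(\kappa^2)$, so we may assume $\log n=O(d)$. Now apply
Theorems~\ref{thm:sparse} and~\ref{thm:lower}(b).
\end{proof}

\begin{algorithm}[H]
\caption{Singular value transformation via hierarchical sampling}\label{alg}
\begin{algorithmic}[1]
\STATEx {\bf Input:} $(\Phi,0)$-access to $A$, and $b,p,\eps$ as in
Definition~\ref{def:svt}.
\STATE {\bf Init:} Set $\tilde T_0=\id$ and $\tilde T_1=H$.
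\STATE {\bf Products:} For $2\le m\le d$, implicitly define
$\tilde C_m\approx\tilde T_{\lfloor m/2\rfloor}\tilde T_{\lceil m/2\rceil}$ by
Lemma~\ref{lem:prod}, and $\tilde T_m=2\tilde C_m-\tilde T_{m\bmod2}$.
\STATE {\bf Output:} Implicitly define $M=\sum_ma_m\tilde T_m$, and
$\tilde y\approx Mb$ by Lemma~\ref{lem:vec}.
\STATEx {\bf Queries:} Evaluate the definitions recursively. Compute each estimate
when it is first requested, and store it for later requests.
\STATEx {\bf Sampling:} Repeat the trial of Lemma~\ref{lem:vec} until it returns
an index.
\end{algorithmic}
\end{algorithm}

\section{Correctness of Algorithm~\ref{alg}}

Every stored estimate uses its own random bits. We may therefore analyse the
algorithm as if all estimates were computed in advance, in the order of their
definition. We repeatedly use the median of means: if a complex random variable
has variance at most $\sigma^2$, then $O(\xi^{-2}\log(1/\eta))$ samples give its
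mean to within $\xi\sigma$ with probability $1-\eta$. This does not require
knowing $\sigma$.

Let $Z_k(i)=I'$, where $I$ is the level-$k$ interval containing $i$. The
intervals $Z_1(i),\dots,Z_{L+1}(i)$ partition the index set, and $j\in Z_k(i)$ if
and only if $i\in Z_k(j)$.

\subsection{Multiplying two matrices}

\begin{lemma}[Sampling by bisection]\label{lem:desc}
Let $\nu$ be positive weights on a box or dyadic interval $Q$. Suppose that their
sums over dyadic parts of $Q$ are available within a factor $e^{\pm1/(8L)}$. With
$O(L)$ queries we can draw $z\in Q$ and compute exactly the probability $q_z$ of
drawing it, where $q_z\ge\nu_z/(2\nu(Q))$ for all $z$.
\end{lemma}

\begin{proof}
Halve $Q$ repeatedly in a fixed manner, each time choosing a half with
probability proportional to its reported weight. There are at most $2L$ steps,
and each probability is at least $e^{-1/(4L)}$ times the true one. Their product
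is $q_z$, and $e^{-1/2}>1/2$.
\end{proof}

\begin{lemma}[Products]\label{lem:prod}
Suppose we have $(\Phi,\gamma)$-access to $M$ and $M'$, with
$0<\gamma\le1/(16L)$, and let $\xi,\eta\in(0,\frac12]$. With probability $1-\eta$
we obtain $(\bn{\tilde C}^2+2L,\,6\gamma)$-access to a matrix $\tilde C$ with
$\bn{\tilde C-MM'}\le\xi$. Each query takes
$\poly(\Phi,L,1/\gamma,1/\xi,\log(1/\eta))$ operations and queries to $M,M'$.
\end{lemma}

\begin{proof}
Let $\mu,\mu'$ be the weights of $M,M'$, and let $C=MM'$.

\emph{Auxiliary weights.} If $(i,j)$ lies in a block of level $\ell\le L$, put
\[
\mathcal Z_{ij}=\{Z_k(i):k\ne\ell\}\cup\{Z_k(j):k>\ell\}.
\]
On the diagonal put $\mathcal Z_{ii}=\{Z_k(i):k\le L+1\}$. The intervals $Z_k(j)$
with $k>\ell$ partition $Z_\ell(i)$, so $\mathcal Z_{ij}$ partitions the index set
into at most $2L$ intervals. For each $Z\in\mathcal Z_{ij}$, both $i\times Z$ and
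$Z\times j$ are boxes. Indeed, for $k<\ell$ we have $Z_k(i)=Z_k(j)$, and for
$k>\ell$ one of the two sets lies in a level-$k$ block and the other in the block
of $(i,j)$. Define
\[
\nu_{ij}=\sum_{Z\in\mathcal Z_{ij}}\mu(i\times Z)\,\mu'(Z\times j)>0.
\]
Applying Cauchy--Schwarz within each $Z$, and then across $\mathcal Z_{ij}$, gives
$|C_{ij}|^2\le2L\Phi^2\nu_{ij}$.

We claim that the box sums of $\nu$ are available. On the diagonal a box is a
single entry, and we use the definition. For a box $J\times K$ in a block of level
$\ell\le L$, consider the term $Z=Z_k(i)$, summed over $(i,j)\in J\times K$. If
$J$ lies within one level-$k$ interval, then $Z$ does not depend on $i$, and the
sum is $\mu(J\times Z)\mu'(Z\times K)$. Otherwise $J$ is a union of level-$k$
intervals $Y$, and this collection is closed under $Y\mapsto Y'$. Since every
block has weight one, the sum is then
\[
\sum_{Y\subseteq J}\mu(Y\times Y')\,\mu'(Y'\times K)=\mu'(J\times K).
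\]
The terms $Z=Z_k(j)$ are symmetric. Thus $O(L)$ queries give $\nu(Q)$ within a
factor $e^{\pm2\gamma}$ for every box $Q$. Each summed term is at most one, so
$\nu(Q)\le2L$.

\emph{Entries.} For each $Z\in\mathcal Z_{ij}$, independently draw $z\in Z$ by
applying Lemma~\ref{lem:desc} to $\mu$ on $i\times Z$. Add up the numbers
$M_{iz}M'_{zj}/q_z$. The result has mean $C_{ij}$ and variance at most
\[
\sum_Z\sum_{z\in Z}\frac{|M_{iz}|^2}{q_z}|M'_{zj}|^2
\le\sum_Z2\Phi\mu(i\times Z)\cdot\Phi\mu'(Z\times j)=2\Phi^2\nu_{ij}.
\]
Let $\tilde C_{ij}$ be a median of means with error at most
$\xi\sqrt{\nu_{ij}/(2L)}$. A union bound over the $4^L$ entries costs a factor
$O(L+\log(1/\eta))$ in the number of samples. So with probability $1-\eta/2$ we
have $\bn{\tilde C-C}\le\xi$, and $|\tilde C_{ij}|^2\le8L\Phi^2\nu_{ij}$ for all
$i,j$. Fix such a $\tilde C$.

\emph{Resetting the weights.} Let $\tau_{ij}=|\tilde C_{ij}|^2+\nu_{ij}$. Given a
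box $Q$, draw $z\in Q$ by applying Lemma~\ref{lem:desc} to $\nu$. The variable
$|\tilde C_z|^2/q_z$ has mean $\nrm{\tilde C_Q}_F^2$ and lies in
$[0,16L\Phi^2\nu(Q)]$. With polynomially many samples we estimate its mean within
$\gamma\nu(Q)/2$. With probability $1-\eta/2$ this succeeds for all of the at
most $4^{L+1}$ boxes. Add the reported value of $\nu(Q)$ to this estimate. Since
$e^{2\gamma}+\gamma/2\le e^{3\gamma}$ and $e^{-2\gamma}-\gamma/2\ge e^{-3\gamma}$,
we get $\tau(Q)$ within a factor $e^{\pm3\gamma}$.

The weights of $\tilde C$ are $\tilde\mu=\tau/\tau(B)$ on each block $B$. Their
box sums are available within a factor $e^{\pm6\gamma}$, and
$|\tilde C_{ij}|^2\le\tau(B)\tilde\mu_{ij}\le(\bn{\tilde C}^2+2L)\tilde\mu_{ij}$.
\end{proof}

Linear combinations need no estimation. If we have $(\Phi,\gamma)$-access to each
$M^{(t)}$ and $\nrm a_1\ge1$, then by Cauchy--Schwarz the weights
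$\sum_t|a_t|\mu^{(t)}/\nrm a_1$ give
\begin{equation}\label{eq:lin}
(\nrm a_1^2\,\Phi,\gamma)\text{-access to }\textstyle\sum_ta_tM^{(t)}.
\end{equation}
For $0<\nrm a_1<1$ the same weights give $(\Phi,\gamma)$-access.

\subsection{The required precision for repeated squaring}

From now on $2^L$ is the dimension of $H$. Order its indices so that $(i,0)$ and
$(i,1)$ are consecutive. For $i\ne j$, give each of the four positions
$((i,\cdot),(j,\cdot))$ the weight $(\mu_{ij}+\mu_{ji})/8$, where $\mu$ are the
weights of $A$. The remaining blocks of $H$ are single entries. This gives
$(8\Phi,0)$-access to $H$. Uniform weights give $(1,0)$-access to $\id$.

\begin{lemma}[Chebyshev polynomials]\label{lem:cheb}
Let $\delta,\eta\in(0,\frac12]$. There is a number $\Psi=O(d^4L\Phi)$ for which
the following holds. We can run Lemma~\ref{lem:prod} with
$1/\xi,1/\gamma\le\poly(d,L,1/\delta)$ so that, with probability $1-d\eta$, for
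all $m\le d$ we have $\nrm{\tilde T_m-T_m(H)}\le\delta$ and
$(\Psi,\frac1{16L})$-access to $\tilde T_m$.
\end{lemma}

\begin{proof}
Let $P_I$ be the projector onto the coordinates in a dyadic interval $I$. Define
\[
\nrm M_*=\nrm M+\lambda\max_I\nrm{[P_I,M]}_F,
\qquad \lambda=\frac1{4d^2\sqrt{L\Phi}}.
\]
This norm is submultiplicative, because $[P,MM']=[P,M]M'+M[P,M']$. The blocks of
one level occupy disjoint rows and columns, so $\nrm M\le(L+1)\bn M$. The support
of $[P_I,M]$ is covered by $2L$ blocks, so $\nrm{[P_I,M]}_F\le\sqrt{2L}\bn M$.
Conversely, an off-diagonal block $M_{I\times I'}$ is a submatrix of $[P_I,M]$,
and diagonal entries are at most $\nrm M$. Hence
\begin{equation}\label{eq:norms}
\lambda\bn M\le\nrm M_*\le4L\bn M.
\end{equation}

In an eigenbasis of $H$, with eigenvalues $z_u$, the entries of $[P,f(H)]$ are
$P_{uv}(f(z_v)-f(z_u))$. Since $|T_m'|\le m^2$ on $[-1,1]$, we get
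$\nrm{[P_I,T_m(H)]}_F\le d^2\nrm{[P_I,H]}_F\le d^2\sqrt{2L\cdot8\Phi}$. Therefore
$\nrm{T_m(H)}_*\le2$ for all $m\le d$.

Set
\[
h_*=\lceil\log_2d\rceil,\qquad \xi=\frac{\delta}{10^{h_*}L},\qquad
\gamma_h=\frac{6^{h-h_*}}{16L},\qquad \Psi=9\Big(\frac9{\lambda^2}+2L\Big),
\]
and $e_h=\frac89(10^h-1)L\xi$, so that $e_h\le\delta$ for $h\le h_*$. We show by
induction on $h$ that for $m\le\min(2^h,d)$ we have
$\nrm{\tilde T_m-T_m(H)}_*\le e_h$ and $(\Psi,\gamma_h)$-access to $\tilde T_m$.
The case $h=0$ is clear.

For $2^{h-1}<m\le2^h$, apply Lemma~\ref{lem:prod} with $\gamma=\gamma_{h-1}$.
Recall that $T_m=2T_{\lfloor m/2\rfloor}T_{\lceil m/2\rceil}-T_{m\bmod2}$.
Submultiplicativity and~\eqref{eq:norms} give
\[
\nrm{\tilde T_m-T_m(H)}_*\le2\big(4e_{h-1}+e_{h-1}^2+4L\xi\big)
\le10e_{h-1}+8L\xi=e_h.
\]
Consequently $\tilde C_m=(\tilde T_m+\tilde T_{m\bmod2})/2$ satisfies
$\nrm{\tilde C_m}_*\le3$, and so $\bn{\tilde C_m}\le3/\lambda$. Thus
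Lemma~\ref{lem:prod} provides $(\Psi/9,\gamma_h)$-access to $\tilde C_m$. We also
have such access to $\id$ and $H$, so~\eqref{eq:lin} gives
$(\Psi,\gamma_h)$-access to $\tilde T_m$.
\end{proof}

\subsection{Sampling from the approximate solution}

It remains to multiply by $b$. Length-square access does not reveal the norm of
$b$ on an interval, so we cannot evaluate the natural proposal distribution for
rejection sampling. We use a random acceptance weight instead, and bound its
second moment.

\begin{lemma}[Applying a matrix to a vector]\label{lem:vec}
Suppose we have $(\Phi,\frac1{8L})$-access to $M$ and length-square access to a
unit vector $b$. Let $\xi,\eta\in(0,\frac12]$ and $L_1=L+1$. With probability
$1-\eta$ we obtain queries to a vector $\tilde y$, and a trial that returns each
index $i$ with some probability $\pi_i$ and otherwise fails, such that
\[
\nrm{\tilde y-Mb}\le L_1\xi,\qquad
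\sum_i\big|\pi_i/\xi-|\tilde y_i|^2\big|\le10L_1^4\Phi^2\xi.
\]
A query or trial takes $\poly(\Phi,L,1/\xi,\log(1/\eta))$ operations and accesses
to $M,b$.
\end{lemma}

\begin{proof}
For each $i$ and $k$, with $Z=Z_k(i)$, put
\[
\alpha_{ik}=\mu(i\times Z),\quad \sigma_{ik}^2=\alpha_{ik}\nrm{b_Z}^2,\quad
y_{ik}=\sum_{j\in Z}M_{ij}b_j,\quad u_{ik}=\sum_{j\in Z}|M_{ij}b_j|.
\]
Blocks have weight one, so $\sum_i\sigma_{ik}^2=1$ for each $k$. Also
$|y_{ik}|\le u_{ik}\le\sqrt\Phi\,\sigma_{ik}$. Drawing $j\in Z$ by
Lemma~\ref{lem:desc} gives unbiased estimators $M_{ij}b_j/q_j$ and
$|M_{ij}b_j|/q_j$ with variance at most $2\Phi\sigma_{ik}^2$. So with probability
$1-\eta$ we get stored estimates $\tilde y_{ik},\tilde u_{ik}$ that all have error
at most $\xi\sigma_{ik}$. Then $\tilde y_i=\sum_k\tilde y_{ik}$ satisfies the
first bound.

Let $v_{ik}=\max(\tilde u_{ik},|\tilde y_{ik}|)$, so that
$|v_{ik}-u_{ik}|\le\xi\sigma_{ik}$ and $v_{ik}\le2\sqrt\Phi\,\sigma_{ik}$. Let
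$\chi_i=|\tilde y_i|^2/\sum_kv_{ik}^2$, with $0/0=0$. By Cauchy--Schwarz,
$\chi_i\le L_1$.

The trial uses fresh randomness. Draw $j$ from $q^{(b)}$ and $k\in[L_1]$
uniformly. Then draw $i\in Z_k(j)$ by applying Lemma~\ref{lem:desc} to the weights
$\alpha_{ik}$, which sum to one on $Z_k(j)$. Call the probability of this last
choice $q_{ik}\ge\alpha_{ik}/2$. Return $i$ with probability $\min(1,\xi W)$,
where
\[
W=\frac{L_1\,\chi_i\,v_{ik}\,|M_{ij}|}{|b_j|\,q_{ik}}.
\]
The contribution of index $i$ to $\E W$ is $w_i=\chi_i\sum_kv_{ik}u_{ik}$. Since
$|\tilde y_i|^2=\chi_i\sum_kv_{ik}^2$,
\[
\sum_i\big|w_i-|\tilde y_i|^2\big|\le L_1\sum_{i,k}v_{ik}\,\xi\sigma_{ik}
\le2L_1^2\sqrt\Phi\,\xi.
\]
In the second moment the factors $|b_j|^2$ cancel:
\[
\E W^2\le L_1\sum_{i,k}\chi_i^2v_{ik}^2\sum_{j\in Z_k(i)}\frac{|M_{ij}|^2}{q_{ik}}
\le2\Phi L_1^3\sum_{i,k}v_{ik}^2\le8L_1^4\Phi^2.
\]
Finally $\sum_i|\pi_i/\xi-w_i|=\E\max(W-1/\xi,0)\le\xi\,\E W^2$, and the second
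bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Use Lemma~\ref{lem:cheb} with $\delta=\eps^2/(32d)$ and $\eta=\eps/(d+1)$. Then
$M=\sum_ma_m\tilde T_m$ satisfies $\nrm{M-p(H)}\le\eps^2/16$, and~\eqref{eq:lin}
gives $(4(d+1)^2\Psi,\frac1{16L})$-access to it. Apply Lemma~\ref{lem:vec} with
$\xi=1/\poly(\Phi,d,L,1/\eps)$ so small that its two bounds are at most
$\eps^2/16$ and $\eps^3/8$. The total failure probability is at most $\eps$.

Now $\nrm{\tilde y-y}\le\eps^2/8\le\eps\nrm y/8$ and
$\nrm{\tilde y}^2\ge\eps^2/2$. By~\eqref{eq:tv}, $q^{(\tilde y)}$ is
$\eps/4$-close to $q^{(y)}$. The output of a successful trial is within
$(\eps^3/8)/\nrm{\tilde y}^2\le\eps/4$ of $q^{(\tilde y)}$. A trial succeeds with
probability at least $\xi\eps^2/4$. We return an arbitrary index after
$O(\log(1/\eps)/(\xi\eps^2))$ failures, which adds at most $\eps/4$ to the error.
\end{proof}

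\section{Complexity of Algorithm~\ref{alg}}

All parameters chosen above are polynomial in $K=\Phi d\log n/\eps$. So a query to
$\tilde T_m$ with $m\le2^h$ takes $K^{O(1)}$ operations, including look-ups of
stored values, and $K^{O(1)}$ queries to matrices $\tilde T_{m'}$ with
$m'\le2^{h-1}$. A query or sample of the output takes $K^{O(1)}$ operations and
queries to the $\tilde T_m$. The recursion has depth $\lceil\log_2d\rceil$, so the
cost is $K^{O(\log d)}$. This proves Theorem~\ref{thm:cplx}.

In the rest of this section we bound $\Phi$ for sparse matrices and for kernels.
Their blocks need not be small: every ordering of the planar grid has a cut with
$\Omega(\sqrt n)$ edges. We repair this by deleting a few entries at random.

\subsection{Deleting entries at random}

\begin{lemma}[Hybrid argument]\label{lem:hybrid}
Let $\tilde A$ be a random matrix with $\nrm{\tilde A}\le1$, and let
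$\beta=\eps^3/(40d^3)$. Suppose that $\E\nrm{(\tilde A-A)v}^2\le\beta^2$ and
$\E\nrm{(\tilde A-A)^\dagger v}^2\le\beta^2$ for every fixed unit vector $v$. Then
solving the singular value transformation problem for $\tilde A$ with precision
$\eps/10$ solves it for $A$ with precision $\eps$.
\end{lemma}

\begin{proof}
Form $\tilde H$ from $\tilde A$, and let $\Delta=\tilde H-H$. The differences
$E_m=T_m(\tilde H)-T_m(H)$ satisfy $E_0=0$, $E_1=\Delta$ and
$E_{m+1}=2\tilde HE_m-E_{m-1}+2\Delta T_m(H)$. Hence
\[
E_m=U_{m-1}(\tilde H)\Delta+2\sum_{j=1}^{m-1}U_{m-1-j}(\tilde H)\,\Delta\,T_j(H).
\]
We have $\nrm{U_k(\tilde H)}\le k+1$. The vectors $T_j(H)b$ are not random and
have norm at most one. Thus $\E\nrm{E_mb}\le m^2\beta$, and
$\E\nrm{p(\tilde H)b-y}\le2d^3\beta=\eps^3/20$. By Markov's inequality,
$\nrm{p(\tilde H)b-y}\le\eps\nrm y/10$ with probability at least $1-\eps/2$. The
claim follows from the triangle inequality and~\eqref{eq:tv}.
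\end{proof}

\subsection{Sparse matrices}

A \emph{layout of width $W$} consists of a set $X$ of deleted vertices and an
ordering of all vertices, such that at most $W$ edges of $\Gamma-X$ join any
prefix of the ordering to its complement. The separator step in the next proof is
that of~\cite{PRS}, with weights as in~\cite{Dv}.

\begin{lemma}[Layouts]\label{lem:layout}
For $\rho\in(0,1)$ there is $r=O(\rho^{-1}\log^2n)$ with the following property.
In time $\poly(n,1/\rho)$ we can find a list of layouts of width
$O(s\,r\,\omega_r(\Gamma)^2\log n)$, such that each vertex is deleted in at most a
$\rho$ fraction of them.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\log_2n\rfloor+1$, $\theta=\rho/(4\ell)$,
$r=2\lceil3\ln n/\ln(1+\theta)\rceil$ and $\omega=\omega_r(\Gamma)$. First fix
vertex weights $w_v\ge1$ with total at most $n^3$.

\emph{Separators.} Given a non-empty vertex set $V$, we find $S,X\subseteq V$ with
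$|S|\le\omega(1+\omega r)$ and $w(X)\le\theta w(V)$, such that every component of
$\Gamma[V]-S-X$ has at most $|V|/2$ vertices.

We maintain an active set $C$, a set $X$, and a family of disjoint, pairwise
adjacent trees of radius at most $r$ in $V\setminus C$. There are thus never more
than $\omega$ trees. The invariant is that every neighbour of $C$ in
$V\setminus C$ lies in $X$ or in a tree. Initially $C=V$, and $X$ and the family
are empty. While $|C|>|V|/2$, discard the trees with no neighbour in $C$, and then
do one of the following.
\begin{itemize}
\item If $\Gamma[C]$ has diameter at most $r$, take a breadth-first tree of
$\Gamma[C]$. Keep its root and, for each tree in the family, the path to one
neighbour of that tree. This gives a tree with at most $1+\omega r$ vertices. Move
it from $C$ to the family.
\item Otherwise, take two vertices at distance more than $r$ in $\Gamma[C]$. Around
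each of them some ball $B_j$ of $\Gamma[C]$, of radius $j\le r/2$, satisfies
$w(B_{j+1})\le(1+\theta)w(B_j)$, since otherwise the weight would exceed $n^3$.
The two balls are disjoint, so one has at most $|V|/2$ vertices. For that ball,
add $B_{j+1}\setminus B_j$ to $X$ and remove $B_{j+1}$ from $C$.
\end{itemize}
Both steps shrink $C$ and preserve the invariant. The removed balls are disjoint,
so $w(X)\le\theta w(V)$. At the end let $S$ be the union of the trees, and let
$C^-$ be the active set before the last step. Every component of $\Gamma[V]-S-X$
lies in $V\setminus C^-$, in the final $C$, or in the ball $B_j$ of the last step
if there is one. Each of these sets has at most $|V|/2$ vertices.

\emph{One layout.} Start with $V=[n]$. List $S\cup X$ first, and then list the
components one after another, each laid out recursively. The recursion has at most
$\ell$ levels, and the sets $V$ on one level are disjoint intervals of the
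ordering. So the deleted vertices carry at most a fraction $\ell\theta=\rho/4$ of
the weight.

Consider a surviving edge that crosses a given cut, and the deepest call whose set
$V$ contains both its ends. One end lies in the set $S$ of that call, and $V$
meets both sides of the cut. At most $\ell$ calls meet both sides. So the width is
at most $\ell s\,\omega(1+\omega r)$.

\emph{The list.} Start with unit weights, and repeat $T=\lceil4\ln n/\rho\rceil$
times: compute a layout and double the weights of its deleted vertices. The total
weight stays below $ne^{\rho T/4}\le\min(n^3,2^{\rho T})$. So the weights remain
admissible, and no vertex is deleted more than $\rho T$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Apply Lemma~\ref{lem:layout} with $\rho=\beta^2/2$, where $\beta$ is from
Lemma~\ref{lem:hybrid}, and let $W$ be the width bound. For each layout, the table
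stores the ordering, the deleted set, and the surviving edges in each block.

Choose a layout at random. Let $P$ project onto the surviving vertices, and put
$\tilde A=PAP$. For a fixed unit vector $v$,
\[
\E\nrm{(A-\tilde A)v}^2=\E\nrm{(\id-P)Av}^2+\E\nrm{PA(\id-P)v}^2\le2\rho,
\]
and the same holds for the adjoint. So Lemma~\ref{lem:hybrid} applies.

Reorder the indices according to the layout; this preserves length-square access
to $b$. The rows and columns of an off-diagonal block lie on opposite sides of a
cut. So the block has at most $W$ possibly non-zero entries, each of modulus at
most one, and the table lists their positions. Reading them gives any box sum in
the block. By~\eqref{eq:ds} we have $(W+1,0)$-access to $\tilde A$ at cost $O(W)$
per query, and Theorems~\ref{thm:corr} and~\ref{thm:cplx} finish the proof.
\end{proof}

\subsection{Decaying kernels}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
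We use the standard randomly shifted quadtree. Pad so that $m$ is a power of two.
Translate the grid into $[2m]^D$ by a uniform vector in $\{0,\dots,m-1\}^D$, and
order $[2m]^D$ by interleaving the bits of the coordinates. For $i\ne j$ let
$t(i,j)$ be the side of the smallest dyadic cube containing both translated
points. On an off-diagonal block $I\times I'$ this is a constant $t$, with
$|I|\le t^D$.

Let $\rho=\beta^2/(2D)$, and obtain $\tilde A$ by deleting the entries with
$t(i,j)>\nrm{i-j}_\infty/\rho$. Let $u$ be the largest power of two not exceeding
$\nrm{i-j}_\infty/\rho$. Entry $(i,j)$ is deleted only if the two points fall into
different dyadic cubes of side $u$. This has probability at most
$D\nrm{i-j}_\infty/u\le2D\rho$. The rows and columns of $\tilde A$ have
$\ell_1$-norm at most one, so $\nrm{\tilde A}\le1$. By Cauchy--Schwarz in each
row,
\[
\E\nrm{(A-\tilde A)v}^2\le\sum_{i,j}\Pr[(i,j)\text{ deleted}]\,|A_{ij}||v_j|^2
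\le\beta^2\nrm v^2,
\]
and likewise for the adjoint. So Lemma~\ref{lem:hybrid} applies.

A surviving entry in $I\times I'$ has modulus at most
$c(\rho t)^{-D}\le c\rho^{-D}/|I|$, and diagonal entries have modulus at most one.
Hence the uniform weights $\mu_{ij}=|I|^{-2}$ give $(c^2\rho^{-2D},0)$-access to
$\tilde A$. Apply Theorems~\ref{thm:corr} and~\ref{thm:cplx}.
\end{proof}

\section{Optimality of Algorithm~\ref{alg}}

We now prove Theorem~\ref{thm:lower}, using two published results. Let $m$ be a
power of two and $\mathsf H$ the $m\times m$ orthogonal Walsh--Hadamard matrix.
For $x,x'\in[-1,1]^m$ define
\[
\phi(x,x')=e_1^T\,\mathsf H\,\mathrm{diag}(x')\,\mathsf H\,\mathrm{diag}(x)\,
\mathsf H\,e_1 .
\]
\emph{Forrelation} is the partial function $f$ on $\{\pm1\}^{2m}$ with value $1$
if $\phi\ge3/5$ and $-1$ if $|\phi|\le1/100$. Its bounded-error randomized query
complexity is $\mathsf R(f)=\Omega(\sqrt m/\log m)$~\cite{AA}. Second, block
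composition of partial Boolean functions satisfies
$\mathsf R(g\circ g')=\Omega(\mathsf R(g)\sqrt{\mathsf R(g')})$, with an absolute
constant~\cite{GLSS}.

\subsection{Linear systems from networks}

We encode computations in triangular systems, in the spirit of the hardness proof
in~\cite{HHL}. A \emph{network} is an acyclic digraph with terminals $\vin,\vout$,
total degree at most $4$, and real edge weights bounded by an absolute constant.
Let $N_{vu}$ be the weight of the edge $u\to v$, and let $G=(\id-N)^{-1}$. The
\emph{gain} is $g=G_{\vout,\vin}$, and the \emph{terminal norm} is
$\max(\nrm{Ge_\vin},\nrm{G^Te_\vout})$.

\begin{lemma}[Reading the gain]\label{lem:read}
Let $\Gamma$ contain the graph of a network with $\vin\neq\vout$, in which each
weight depends on at most one input bit of a partial function $f'$. Suppose that
$\nrm G\le B$ on all valid inputs, that $g\ge1/2$ when $f'=1$, and that
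$|g|\le1/10$ when $f'=-1$. Then $R(\Gamma,\kappa)=\Omega(\mathsf R(f'))$ whenever
$\kappa$ is at least a sufficiently large constant times $B^2$.
\end{lemma}

\begin{proof}
Extend $N$ by zeros to all vertices of $\Gamma$. Let $D$ be diagonal, with entry
$B$ at the terminals and $1$ elsewhere. Let $A$ be $(\id-N)D^{-1}$, divided by a
constant so that $\nrm A\le1$. Then $A$ has pattern $\Gamma$ and
$\nrm{A^{-1}}=O(B^2)$. The solution for $b=e_\vin$ is proportional to $DGe_\vin$.
This vector has entries $B$ and $Bg$ at the terminals, and norm at most $B$
elsewhere. So a sample equals $\vout$ with probability at least
$g^2/(2+g^2)\ge1/9$ in one case, and at most $g^2\le1/100$ in the other. A
constant number of samples with error $1/50$ decide $f'$.
\end{proof}

\begin{lemma}[Substitution]\label{lem:sub}
In an outer network, mark some edges $e=(u_e,v_e)$ with weights $|c_e|\le1$.
Replace each by an edge of weight $c_e$ from $u_e$ to the input of an inner
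network, and an edge of weight $1$ from its output to $v_e$. Suppose that the
inner networks have gains $g_e$, matrices $\nrm{G_e}\le B$, and terminal norms at
most $P$. Let $G_0$ be the matrix of the outer network with marked weights
$c_eg_e$, and let
\[
\Lambda^2=\max\Big(\sum_e|(G_0)_{u_e,\vin}|^2,\ \sum_e|(G_0)_{\vout,v_e}|^2\Big).
\]
Then the new network has gain $(G_0)_{\vout,\vin}$, terminal norm at most
$\nrm{G_0}+\Lambda P$, and $\nrm G\le B+(1+2P)^2\nrm{G_0}$.
\end{lemma}

\begin{proof}
Write the solution of $z=Nz+a$ in terms of its outer part $z_0$ and inner parts
$z_e$. Eliminating the inner parts gives
\[
z_e=G_ea_e+c_e(z_0)_{u_e}G_ee_\vin,\qquad
z_0=G_0\Big(a_0+\sum_e(G_ea_e)_\vout\,e_{v_e}\Big).
\]
Since degrees are at most $4$, we get $\nrm{z_0}\le\nrm{G_0}(1+2P)\nrm a$ and
$\nrm z\le B\nrm a+(1+2P)\nrm{z_0}$. If $a$ is the basis vector at the outer
input, then $z_0=G_0e_\vin$ and $\nrm z\le\nrm{G_0}+\Lambda P$. The bound at the
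output follows in the same way after reversing all edges.
\end{proof}

A product of matrices defines a layered network, with one layer of edges for each
factor. Each power of $N$ is then a shifted direct sum of products of consecutive
factors. So $\nrm G$ is at most the number of vertex layers times the largest norm
of such a product, including the empty one.

\subsection{Patterns with a large shallow clique minor}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Write $\phi(x,x')$ as a product of $O(\log m)$ contractions: a binary tree of
isometries preparing the uniform vector, $\mathrm{diag}(x)$, the stages of the
fast Hadamard transform, $\mathrm{diag}(x')$, and the transposed tree. Insert an
identity between consecutive factors. This gives a network of degree at most $3$
with $O(m\log m)$ vertices, gain $\phi$, and $\nrm{G}=O(\log m)$. Let
$\omega=\omega_r(\Gamma)$, and choose $m=\Theta(\omega/\log\omega)$ so that there
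are at most $\omega$ vertices.

Assign to each vertex its own tree of the clique minor, and to each edge an edge
of $\Gamma$ between the two trees. Each tree then has at most three attachment
points. These are joined to their median in the tree by paths of length at most
$2r$ that meet only at the median. So $\Gamma$ contains a subdivision of the
network with at most $4r$ new vertices on each edge.

Lemma~\ref{lem:sub}, with paths of unit weights as inner networks, shows that the
subdivision has gain $\phi$ and $\nrm G=O(r^2\log n)$. By Lemma~\ref{lem:read},
$R(\Gamma,\kappa)=\Omega(\sqrt m/\log m)$ for $\kappa\ge Cr^4\log^2n$. This is at
least $\omega^{1/3}$ for large $\omega$.
\end{proof}

\subsection{Planar patterns}

We compose Forrelation with itself, as in recursive Fourier sampling~\cite{BV}.
Making one level planar costs $\poly(m)$, but Lemma~\ref{lem:sub} shows that these
costs do not multiply across levels.

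\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
We need two planar networks, with terminals of degree at most two on the outer
face.

\emph{The network $\mathcal F$.} By Givens elimination, $\mathsf H$ is a product
of a diagonal sign matrix and $O(m^2)$ rotations of adjacent coordinates by angles
$|\theta|\le\pi/2$. Each rotation is a product of three shears, with coefficients
$-\tan\frac\theta2$, $\sin\theta$, $-\tan\frac\theta2$ in $[-1,1]$. Substitute this
into the definition of $\phi$. The resulting layered network consists of $m$
horizontal wires, with at most one further edge per layer, joining adjacent wires.
It is planar of degree at most $4$, and its terminals are the ends of the first
wire.

Mark the $2m$ edges that carry $x,x'$. For any marked weights in $[-1,1]$, a
product of consecutive factors is a contraction apart from at most four shears at
its ends. So $\nrm{G_0}=O(m^2)$. The products from the input to either marked
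layer, and from either marked layer to the output, are contractions. So
$\Lambda^2\le2$. Also $|\phi|\le1$, and changing every marked weight by at most
$0.01$ within $[-1,1]$ changes $\phi$ by at most $0.02$.

\emph{The network $\mathcal Q$.} By the Weierstrass theorem, fix a real polynomial
$q(z)=\sum_{j=0}^kc_jz^j$ that maps $[-1,1]$ into itself, $[0.58,1]$ into
$[0.99,1]$, and $[-0.03,0.03]$ into $[-1,-0.99]$. Let $\mathcal Q$ be a ladder
with marked edges $u_{j-1}\to u_j$, rungs $u_j\to v_j$ of weight $c_j$, and edges
$v_{j-1}\to v_j$ of weight $1$. Its terminals are $u_0$ and $v_k$. If all marked
weights equal $z\in[-1,1]$, then the gain is $q(z)$, and $\nrm{G_0}$ and $\Lambda$
are $O(1)$.

\emph{Recursion.} Let $f_j$ be the $j$-fold block composition of $f$. Let
$\mathcal A_1$ be $\mathcal F$ with the input bits as marked weights. Obtain
$\mathcal B_j$ by substituting copies of $\mathcal A_j$, all on the same input,
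into $\mathcal Q$. Obtain $\mathcal A_{j+1}$ by substituting $2m$ copies of
$\mathcal B_j$, on disjoint inputs, into $\mathcal F$. In both cases $c_e=1$.
Substitution preserves planarity, the degree bounds, and the position of the
terminals.

By induction, on valid inputs all these gains lie in $[-1,1]$. The gain of
$\mathcal A_j$ is at least $0.58$ if $f_j=1$, and at most $0.03$ in modulus if
$f_j=-1$. The gain of $\mathcal B_j$ is within $0.01$ of $f_j$.

Take $m=2^h$. In each of the fewer than $2h$ substitutions leading to
$\mathcal A_h$, the terminal norm goes from $P$ to $O(m^2+P)$, and the bound on
$\nrm G$ grows by an additive $O(m^2P^2)$. So $\mathcal A_h$ has
$\nrm G=2^{O(h)}$, and it has $m^{O(h)}$ vertices. On the other hand,
$\mathsf R(f_{j+1})=\mathsf R(f_j\circ f)\ge m^{1/5}\,\mathsf R(f_j)$ for large
$m$, so $\mathsf R(f_h)\ge2^{h^2/5}$. Apply Lemma~\ref{lem:read} with
$h=\lfloor c\log\kappa\rfloor$ for a small constant $c>0$.
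\end{proof}

\section{Discussion}

We showed that length-square sampling reaches well beyond low-rank matrices. Low
rank across a hierarchy of cuts is enough, even if it appears only after a random
deletion of entries. For sparse matrices nothing else is needed: a pattern either
has such a hierarchy, or it contains a shallow clique minor large enough to host a
Fourier transform. This makes the suggestion of~\cite{GLT} precise. The price of
full rank is that the overhead becomes quasi-polynomial, and planar systems show
that it must be paid. We have not optimised the constants in the exponents, and
the algorithm is not meant to be practical.

Theorem~\ref{thm:sparse} uses knowledge of the pattern. Its table plays the role
of the symbolic analysis in a sparse direct solver, and its time bound assumes
that the table is available. We do not know whether a similar bound holds when the
pattern can only be explored through neighbour queries. Our hard instances are
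non-symmetric, and it would be interesting to have the same classification for
Hermitian matrices. Finally, we do not know whether $\kappa^{\Theta(\log\kappa)}$
is also the correct complexity for trees.

\end{document}
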